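\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}

\title{\bfseries Approximate Minimization and Proper Learning of DNF under the
Uniform Distribution:\\ Tight NP-Hardness at Constant Error}
\author{Claude}
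\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a Boolean function $f$ that has an $s$-term DNF, we study the problem of finding a
small DNF that agrees with $f$ on all but an $\eps$ fraction of the inputs. When $f$ is
presented by an oracle, this is proper learning of DNF with membership queries under the
uniform distribution. Feldman proved that the problem is NP-hard when $\eps$ is inverse
polynomial. His result leaves open a polynomial-time algorithm for every fixed $\eps>0$.

Our main result rules this out. For every sufficiently small constant $\eps$, it is NP-hard
to distinguish functions that have an $s$-term DNF from functions that are $\eps$-far from
every DNF with $c\,s\log(1/\eps)$ terms, where $c>0$ is an absolute constant. This holds
even if $f$ is given explicitly as a decision tree of logarithmic depth. The factor
$\log(1/\eps)$ is tight up to a constant, since the greedy algorithm attains it in
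quasi-polynomial time. The main ingredient is an embedding of bounded-degree covering
problems into a constant fraction of the hypercube, built from Hamming spheres and long
paths in a sparse graph.
\end{abstract}

\section{Introduction}

A Boolean function $f:\zo^N\to\zo$ is an \emph{$s$-term DNF} if it is the OR of at most $s$
conjunctions of literals. Equivalently, $f^{-1}(1)$ is a union of at most $s$ subcubes.
Finding a short DNF for a given function is a basic task of logic design, going back to
Quine~\cite{Quine}. Learning such a formula has been a central problem of computational
learning theory since Valiant introduced the PAC model~\cite{Valiant}.

The most favourable of the standard learning models lets the learner query $f$ at points of
its choice and measures error under the uniform distribution. In this model Jackson's
algorithm~\cite{Jackson} learns DNF in polynomial time, but its hypothesis is a majority of
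parities. A learner whose hypothesis is itself a DNF is called \emph{proper}. We ask whether
an efficient proper learner can return a DNF about as short as the target when it is allowed
a constant error. The following decision problem underlies this question. Here
$\dist(f,g):=\Pr_x[f(x)\neq g(x)]$ for uniform $x$.

\begin{definition}[\textsc{$(\eps,\alpha)$-Approximate DNF Minimization}]
Let $\eps>0$ and $\alpha\ge1$. The input is an integer $s$ and a decision tree computing a
function $f:\zo^N\to\zo$. The two cases to be told apart are:
\begin{itemize}
\item \textbf{(Yes)} $f$ is an $s$-term DNF.
\item \textbf{(No)} $\dist(f,g)>\eps$ for every DNF $g$ with at most $\alpha s$ terms.
\end{itemize}
\end{definition}

A decision tree can be converted to a DNF or a circuit, and it can be used to answer
membership queries. Hardness for this input format therefore carries over to all of these.

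\subsection{Related Works}

Exact DNF minimization from a truth table was shown to be NP-hard by Masek~\cite{Masek}.
Feldman~\cite{Feldman} proved that, for functions of $N$ variables, it is NP-hard to
approximate within $N^{\gamma}$ for some $\gamma>0$. Allender, Hellerstein, McCabe, Pitassi
and Saks~\cite{AHMPS} obtained a similar factor under quasi-polynomial reductions, and under
such reductions Khot and Saket~\cite{KS} reached every $\gamma<1$.

Hardness of proper learning from random examples goes back to Pitt and Valiant~\cite{PV} and
was strengthened in~\cite{ABFKP,KS}. In these results the distribution is chosen by the
reduction, and the learner cannot make queries. Feldman~\cite{Feldman} answered a question of
Valiant by proving that proper learning of DNF remains NP-hard with membership queries. His
truth-table result also gives hardness under the uniform distribution, by taking the error
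smaller than the weight of one input. Koch, Strassle and Tan~\cite[Section~1.3]{KST} point
out that Feldman's hardness result holds only for inverse-polynomial error. They prove
constant-error hardness for properly learning \emph{decision trees} with queries, under a
distribution chosen by the reduction. To our knowledge, no earlier result excludes a proper
DNF learner for the uniform distribution that makes queries and runs in time
$(Ns)^{O(1/\eps)}$.

On the algorithmic side, Verbeurgt~\cite{Verbeurgt} used greedy covering to learn DNF
properly under the uniform distribution in quasi-polynomial time. Monotone DNF can be learned
properly with queries in polynomial time~\cite{Valiant}. Under the uniform distribution,
decision trees can be learned properly with queries in almost polynomial time~\cite{BLQT}.
The class of $s$-term DNFs can be tested with $\widetilde O(s/\eps)$
queries~\cite{DLM,Bshouty}, although these testers take exponential time.

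A constant error can change DNF size drastically. Blais and Tan~\cite{BT} showed that parity,
which needs $2^{N-1}$ terms, has an $\eps$-approximation with about $2^{(1-2\eps)N}$ terms.
So the counting arguments used for exact minimization cannot be expected to survive errors.

\subsection{Our Contribution}

We show that the problem is NP-hard at constant error, with a gap in size that grows as the
error decreases. Logarithms written $\log$ are to base $2$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,\eps_0>0$ such that, for every fixed $0<\eps\le\eps_0$,
\textsc{$(\eps,\,c\log(1/\eps))$-Approximate DNF Minimization} is NP-hard. The reduction is
deterministic, and the decision trees it produces have depth $\log s+O(\log(1/\eps))$.
\end{theorem}

\begin{corollary}\label{cor:learn}
Fix $0<\eps\le\eps_0/2$. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized
$\mathrm{poly}(N,s)$-time algorithm with membership queries learns $s$-term DNFs under the
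uniform distribution to error $\eps$ by a DNF with at most $\frac c2\,s\log(1/\eps)$ terms.
\end{corollary}

In particular, for every constant $\alpha$ there is a constant error at which learning
$s$-term DNF by $\alpha s$-term DNF is NP-hard. Theorem~\ref{thm:main} also shows that, unless
$\mathrm{NP}=\mathrm{RP}$, no tester for $s$-term DNF runs in polynomial time, even for a
small constant distance.

The factor $\log(1/\eps)$ matches the following guarantee for Verbeurgt's greedy
method~\cite{Verbeurgt}. We claim no novelty for it and include a proof for completeness.

\begin{theorem}\label{thm:greedy}
For $0<\eps<1/2$ and $N\ge2$, an $s$-term DNF on $N$ variables can be learned from uniform
random examples in time $N^{O(\log(s/\eps))}$. With probability at least $2/3$, the output is
a DNF with at most $\lceil s\ln(8/\eps)\rceil$ terms and error at most $\eps/2$.
\end{theorem}

\begin{remark}
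By Theorem~\ref{thm:greedy}, the decision problem with $\alpha=\ln(8/\eps)+1$ can be solved
in randomized quasi-polynomial time. Hence, unless NP has such algorithms, the largest factor
that is NP-hard at error $\eps$ is $\Theta(\log(1/\eps))$. We do not determine the leading
constant. The exponent in the running time of our reduction depends on $\eps$.
\end{remark}

\section{Proof ideas}

\subsection{Proof idea of Theorem~\ref{thm:main}}

We follow the usual plan for reducing set cover to DNF
minimization~\cite{Gimpel,AHMPS,Feldman}. Elements become points of a hypercube, which we
call \emph{addresses}, and each set becomes a subcube containing the addresses of its
elements. This subcube must avoid all other addresses. The standard way to ensure that is to
make the addresses very sparse, but then an approximator can ignore all of them. We need
addresses that fill a constant fraction of the cube, together with a lower bound on DNF size
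that tolerates errors.

\begin{itemize}
\item \textbf{Dense addresses.}
In a random union of Hamming balls of suitable density, the outermost layer has constant
measure. Yet each point of that layer has linearly many coordinates whose flips all lead
inwards. This resembles the large boundary of Talagrand's random DNF~\cite{Talagrand}. We
impose this structure on a \emph{syndrome} of the address. Most coordinates of an address are
edges of a sparse graph, and the syndrome records a parity at each vertex. Flipping a whole
path, along with a terminal coordinate at each end, preserves the syndrome. Flipping only
part of it moves the syndrome inwards. Thus two addresses can be far apart and have no other
address in the subcube between them. There are exponentially many choices of the path, enough
to give each element its own. Many copies of the covering instance then fill a constant
fraction of the cube.

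\item \textbf{Forcing terms to be local.}
The elements of our covering problem are the edges of a bounded-degree multigraph, and every
set consists of edges at one vertex. Each vertex $v$ gets a private block $z_v$ of $L$
variables, and there is one shared block $y$. At the address of an edge $uv$, the function is
zero exactly when $z_u=z_v\neq y$. A correct term covering the point $y=z_u=z_v=p$ must fix
$y$ and use at least $L$ literals of $z_u$ and $z_v$. A term that does this at several
unrelated vertices has too little volume to be useful. The covering problem must be solved
once for each of the $2^L$ values of $p$, which outweighs all auxiliary terms. Amplification
of this general kind also appears in~\cite{AHMPS,Feldman,KST}.

\item \textbf{Forcing local terms to be sets.}
We arrange that edges at a vertex lie in a common set whenever every two of them do. For each
pair that does not, we place a zero of the function between the two addresses. A vertex of
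degree $\Delta$ needs only $O(\Delta^2)$ such zeros. A gap of $C$ can be obtained with
$\Delta=2^{O(C)}$, and every loss in the reduction is $2^{O(C)}$. This gives
$C=\Omega(\log(1/\eps))$.
\end{itemize}

\subsection{Proof idea of Theorem~\ref{thm:greedy}}

Terms of width much larger than $\log(s/\eps)$ can be discarded, and the remaining candidates
can be enumerated. Each greedy step covers about a $1/s$ fraction of the uncovered positive
examples. After $s\ln(1/\eps)+O(s)$ steps, what is left fits within the allowed error.

\section{Background}

We identify $\zo$ with $\F$ and write $[m]=\{1,\dots,m\}$. The support of a vector $w$ is
$\supp(w)$, and $1_Y$ is the indicator vector of a set $Y$. We assume throughout that no term
contains both a variable and its negation, so a term is the indicator of a subcube.
Multigraphs have no loops. Two distinct edges are \emph{adjacent} if they share an endpoint.

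A \emph{label cover} instance is a bipartite multigraph $(V,E)$ with a map $\pi_e:[q]\to[q]$
for each edge $e=uv$, where $u$ denotes the left endpoint. A labelling $a:V\to[q]$ satisfies
$e$ if $\pi_e(a_u)=a_v$. The \emph{value} of the instance is the largest fraction of edges
satisfied by a labelling. The only hardness result we use is the following consequence of
the PCP theorem and parallel repetition.

\begin{fact}[Label Cover~\cite{AS,ALMSS,Raz,Feige}]\label{fact:lc}
For every fixed $0<\gamma<1/2$ there are integers $q,d\le\gamma^{-O(1)}$ such that it is
NP-hard to distinguish $d$-regular label cover instances over $[q]$ of value $1$ from those of
value at most $\gamma$.
\end{fact}

Indeed, the $k$-fold repetition of the clause--variable game for 3SAT-5~\cite{Feige} has
alphabets of size at most $7^k$, degrees $3^k$ and $5^k$, and soundness $2^{-\Omega(k)}$.
Duplicating vertices makes it $15^k$-regular without changing its value.

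We also need sparse graphs in which every large set of vertices contains a long path. Such
graphs were constructed by Alon and Chung~\cite{AC}. The depth-first search argument below is
due to Ben-Eliezer, Krivelevich and Sudakov~\cite{BKS}.

\begin{fact}[Long Paths]\label{fact:path}
Let $m=96k$. In time $2^{O(m)}$ one can construct a graph $G$ on $[m]$ with $O(m)$ edges in
which every set of at least $3k$ vertices contains a path on $k$ vertices.
\end{fact}

\begin{proof}
There are at most $3^m$ pairs of disjoint $k$-sets, and a random edge joins a given pair with
probability at least $2/96^2$. Adding edges greedily, we join every such pair using $O(m)$
edges. Now run depth-first search on a subgraph induced by at least $3k$ vertices. The stack
is always a path, and no edge joins a finished vertex to an unvisited one. Each step lowers
the number of unvisited vertices minus the number of finished vertices by one. So at some
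time these numbers are equal. Both are then less than $k$, and the stack has more than $k$
vertices.
\end{proof}

\section{A hardness reduction for approximate DNF minimization}

The reduction rests on two lemmas. The first describes the addresses.

Let $B,\ell\ge1$. An \emph{index} is a pair $i\in[B]\times\zo^\ell$, and its first component
is its \emph{colour}. A set of indices is \emph{rainbow} if its members have distinct
colours. A \emph{frame} in $\F^n$ consists of a point $h$ and a vector $w_i$ for every index
$i$, such that vectors of different colours have disjoint supports. For a rainbow set $I$, put
\[
h_I:=h+\sum_{i\in I}w_i,\qquad
Q_I:=\Big\{h+w:\ \supp(w)\subseteq\bigcup_{i\in I}\supp(w_i)\Big\}.
\]
The set $Q_I$ is a subcube.

\begin{lemma}[\textsf{Dense Embedding}]\label{lem:embed}
There is an absolute constant $K\ge1$ with the following property. Given $B,\ell\ge1$, one can
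construct in time $2^{O(B\ell)}$ an integer $n$ with $\ell\le n=O(B\ell)$, a set
$X\subseteq\F^n$, and a nonempty list of frames in $\F^n$ such that:
\begin{enumerate}[label=(\roman*)]
\item In each frame, the points $h_I$ for different rainbow sets $I$ are distinct.
\item In each frame and for each rainbow set $I$,
\[
Q_I\cap X=\{h_J:\ J\subseteq I,\ |J|\le2\}.
\]
\item For each rainbow set $I$ with $|I|\le2$ and each $x\in\F^n$, a uniformly random frame
from the list satisfies $\Pr[h_I=x]\le KB^4\,2^{-n}$.
\end{enumerate}
\end{lemma}

The second lemma supplies the covering problem. Consider a multigraph $\Gamma$ in which every
pair of adjacent edges is declared either \emph{compatible} or \emph{incompatible}. A
\emph{bundle} is a set of edges that have a common endpoint and are pairwise compatible. In
particular, a single edge forms a bundle.

\begin{lemma}[\textsf{Bundle Cover}]\label{lem:bundle}
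For every integer $C\ge1$ there is an integer $\Delta=2^{O(C)}$ such that the following
problem is NP-hard, with $\delta:=2^{-8C-3}$. The input is a multigraph $\Gamma$ as above,
with $M$ edges and maximum degree at most $\Delta$, and an integer $\tau\ge M/\Delta$. The
cases to be distinguished are:
\begin{itemize}
\item \textbf{(Yes)} Some $\tau$ bundles cover all edges.
\item \textbf{(No)} Any $C\tau$ or fewer bundles leave at least $\delta M$ edges uncovered.
\end{itemize}
\end{lemma}

We first derive the theorem from these lemmas. They are proved in
Sections~\ref{sec:embed} and~\ref{sec:bundle}.

\subsection{Proof of Theorem~\ref{thm:main}}

Fix an integer $C\ge1$, and let $(\Gamma,\tau)$ be an instance from Lemma~\ref{lem:bundle}. Set
\[
B:=2\Delta,\qquad \Lambda:=KB^4,\qquad \mu:=\frac{\delta}{256\,\Delta^2\Lambda}.
\]
Let $L\ge5$ be the least integer satisfying
\begin{equation}\label{eq:L}
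2^L\ge\Delta\,(1/\mu+2L)\qquad\text{and}\qquad \Delta L\,2^{-L/3}\le 1/2,
\end{equation}
and put $\eps_C:=\delta\mu\,2^{-5L}/16$. These parameters depend only on $C$. We have
$1/\mu=2^{O(C)}$ and $L=O(C)$, so $\eps_C\ge2^{-\kappa C}$ for an absolute constant
$\kappa\ge1$.

\paragraph{Placing copies of the instance.}
Apply Lemma~\ref{lem:embed} with $\ell:=\lceil\log(M/\mu)\rceil$. Then $2^n$ is polynomial in
$M$, and $\mu2^n\ge M$. Greedily colour the edges of $\Gamma$ with $B$ colours so that
adjacent edges get different colours. Give the edges distinct names in $\zo^\ell$. This
identifies edges with indices, and any set of edges with a common endpoint is rainbow.

Let $\cI$ consist of the empty set, all singletons $\{e\}$, and all pairs of adjacent edges.
Then $|\cI|\le2\Delta M$. The \emph{footprint} of a frame is $\{h_I:I\in\cI\}$, which is a
subset of $X$ by (ii). Put $P:=\lceil\mu2^n/M\rceil$, so that
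\begin{equation}\label{eq:P}
\mu2^n\le PM\le2\mu2^n .
\end{equation}
We choose $P$ frames and write $h^j_I$ and $Q^j_I$ for the points and subcubes of the $j$th
one. Call $(j,I)\in[P]\times\cI$ \emph{private} if $h^j_I$ lies in none of the other $P-1$
footprints. By (i), different private pairs give different points.

\begin{claim}\label{cl:private}
The frames can be chosen in polynomial time so that at most $\delta PM/16$ pairs $(j,I)$ are
not private.
\end{claim}

\begin{proof}
Choose the frames one at a time. The earlier footprints contain at most $P|\cI|$ points. By
(iii), the footprint of a random frame contains at most $P|\cI|^2\Lambda2^{-n}$ of these in
expectation. Search the list for a frame that meets this bound. A point lying in $a\ge2$
footprints is counted $a-1\ge a/2$ times during this process. So the number of pairs that are
not private is at most
\[
2P^2|\cI|^2\Lambda2^{-n}\le 8\Delta^2\Lambda\,(PM)^2\,2^{-n}
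\le16\Delta^2\Lambda\mu\,PM=\delta PM/16.\qedhere
\]
\end{proof}

\paragraph{The function.}
The variables are an address $x\in\F^n$, a block $y\in\zo^L$, and a block $z_{j,v}\in\zo^L$
for each $j\in[P]$ and each vertex $v$ of $\Gamma$. We set $f(x,y,z)=0$ in the following two
cases, and $f(x,y,z)=1$ otherwise:
\begin{enumerate}[label=(Z\arabic*)]
\item $x=h^j_{\{e\}}$ for a private pair $(j,\{e\})$ with $e=uv$, and $z_{j,u}=z_{j,v}\neq y$.
\item $x=h^j_{\{e,e'\}}$ for a private pair $(j,\{e,e'\})$, and $e,e'$ are incompatible.
\end{enumerate}
A decision tree for $f$ reads $x$ and then at most three blocks. It has depth at most $n+3L$
and can be written down in polynomial time. The reduction outputs this tree together with
\[
s:=2^{L+1}P\tau .
\]
By \eqref{eq:L}, \eqref{eq:P} and $\tau\ge M/\Delta$, we have $s\ge2^n$. So the depth is at
most $\log s+O(C)$.

\begin{claim}[Completeness]\label{cl:complete}
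If $\tau$ bundles cover $\Gamma$, then $f$ is an $s$-term DNF.
\end{claim}

\begin{proof}
We use three kinds of terms.
\begin{enumerate}[label=(\alph*)]
\item For each address at which $f$ is identically $1$, take the term fixing $x$ to that
address.
\item For each private pair $(j,\{e\})$ with $e=uv$, take $2L$ terms whose OR is
$[x=h^j_{\{e\}}]\wedge[z_{j,u}\ne z_{j,v}]$.
\item For each $j\in[P]$, each $p\in\zo^L$, and each bundle $A$ of the cover, with a chosen
common endpoint $v$, take the term
\[
[x\in Q^j_A]\wedge[y=p]\wedge[z_{j,v}=p].
\]
\end{enumerate}
Terms of kinds (a) and (b) imply $f$. Suppose that a term of kind (c) contains a zero
$(x,y,z)$ of $f$. Then $x\in Q^j_A\cap X$. By (ii), $x=h^j_I$ for some $I\subseteq A$ with
$|I|\le2$, and this $I$ belongs to $\cI$. By privacy and (i), the pair responsible for the
zero must be $(j,I)$. Case (Z1) is impossible because $z_{j,v}=y$. Case (Z2) is impossible
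because $A$ is a bundle. So every term implies $f$.

The only ones of $f$ not covered by (a) and (b) have $x=h^j_{\{e\}}$ and $z_{j,u}=z_{j,v}=y$
for some $j$ and some edge $e=uv$. These are covered by (c), since $e$ lies in a bundle of the
cover. By \eqref{eq:P} and \eqref{eq:L}, the number of terms is at most
\[
2^n+2LPM+2^LP\tau\le(1/\mu+2L)\Delta P\tau+2^LP\tau\le s.\qedhere
\]
\end{proof}

\paragraph{Soundness.}
Suppose that $g$ is a DNF with $s'\le Cs/8$ terms and $\dist(f,g)\le\eps_C$. We show that
$(\Gamma,\tau)$ is not a No instance.

Call an address $x$ \emph{quiet} if $\Pr_{y,z}[f(x,y,z)\neq g(x,y,z)]<2^{-5L}$. By Markov's
inequality, at most $\eps_C2^{5L}2^n\le\delta PM/16$ addresses are not quiet. Call $(j,e)$
\emph{active} if, for every $I\in\cI$ containing $e$, the pair $(j,I)$ is private and $h^j_I$
is quiet. By Claim~\ref{cl:private}, at most $\delta PM/8$ pairs $(j,I)$ fail one of these two
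conditions. Each involves at most two edges, so
\begin{equation}\label{eq:active}
\text{at most $\delta PM/4$ pairs $(j,e)$ are inactive.}
\end{equation}

A \emph{demand} is a triple $(j,e,p)$ with $(j,e)$ active and $p\in\zo^L$. A term $\phi$ of
$g$ \emph{serves} the demand $(j,e,p)$, where $e=uv$, if all of the following hold:
\begin{itemize}
\item the point $h^j_{\{e\}}$ satisfies the $x$-literals of $\phi$;
\item $\phi$ fixes the whole block $y$ to $p$;
\item $\phi$ has at least $L$ literals in the blocks $z_{j,u}$ and $z_{j,v}$ together.
\end{itemize}
The \emph{weight} of this service is $2^{-\out}$, where $\out$ is the number of $z$-literals
of $\phi$ outside these two blocks.

\begin{claim}\label{cl:weight}
Every demand is served with total weight at least $1/2$.
\end{claim}

\begin{proof}
Fix $x=h^j_{\{e\}}$, and assign uniformly random values to the $z$-variables outside $z_{j,u}$
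and $z_{j,v}$. This restricts $f$ and $g$ to the $3L$ variables $(y,z_{j,u},z_{j,v})$. If the
two restrictions differ, they differ on at least a $2^{-3L}$ fraction of the inputs. Since $x$
is quiet, they are equal with probability at least $1-2^{-2L}\ge1/2$.

Suppose they are equal. Then some term $\phi$ survives the restriction and is true at
$(p,p,p)$. Let $p'$ be $p$ with its $a$th bit flipped. The term is false at $(p',p,p)$ and at
$(p,p',p')$, since these are zeros of $f$. So it mentions the $a$th variable of $y$, and the
$a$th variable of $z_{j,u}$ or $z_{j,v}$. As this holds for every $a\in[L]$, the term serves
the demand. The probability that a serving term survives the restriction is exactly its
weight. The claim follows by the union bound.
\end{proof}

Let $|\phi|_z$ be the number of $z$-literals of $\phi$. Terms with $|\phi|_z<L$ serve nothing,
and we ignore them. For every other term, choose a block $z_{j,v}$ containing the largest
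number of its literals, and call $(j,v)$ its \emph{home}. A service of $(j,uv,p)$ by $\phi$ is
\emph{principal} if $|\phi|_z\le3L$ and the home of $\phi$ is $(j,u)$ or $(j,v)$.

\begin{claim}\label{cl:stray}
At most $s'$ demands receive no principal service.
\end{claim}

\begin{proof}
Consider a service by $\phi$ that is not principal, and let $k=|\phi|_z\ge L$. If $k>3L$, then
$\out\ge k-2L\ge k/3$. Otherwise the home block is neither of the two blocks of the demand.
Each of those two then holds at most $\out$ literals, so again $\out\ge k/3$.

The term mentions at most $k$ of the $z$-blocks, and it determines $p$. It therefore serves at
most $\Delta k$ demands. The function $k2^{-k/3}$ decreases for $k\ge5$, so by \eqref{eq:L}
the non-principal services of $\phi$ have total weight at most $\Delta k2^{-k/3}\le1/2$.
Summing over the terms and using Claim~\ref{cl:weight} gives the bound.
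\end{proof}

\begin{claim}\label{cl:isbundle}
The demands principally served by one term have the same $j$ and $p$, and their edges form a
bundle.
\end{claim}

\begin{proof}
The term $\phi$ determines $p$. Its home determines $j$ and a common endpoint of the edges.
Suppose two of the edges, $e$ and $e'$, are incompatible. The $x$-literals of $\phi$ are
satisfied by both $h^j_{\{e\}}$ and $h^j_{\{e'\}}$. These two points differ on all of
$\supp(w_e)\cup\supp(w_{e'})$, since the two supports in frame $j$ are disjoint. So $\phi$
mentions none of these coordinates, and $h^j_{\{e,e'\}}$ also satisfies its $x$-literals.

Since $(j,e)$ is active, the address $h^j_{\{e,e'\}}$ is quiet, and $f$ vanishes there by
(Z2). But at this address $\phi$ is true with probability $2^{-L-|\phi|_z}\ge2^{-4L}$. This is
a contradiction.
\end{proof}

For each pair $(j,p)$, collect the bundles of Claim~\ref{cl:isbundle} that belong to $(j,p)$.
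Add the singleton $\{e\}$ for each demand $(j,e,p)$ that has no principal service. Let
$b_{j,p}$ be the number of bundles collected, and let $u_{j,p}$ be the number of edges they
leave uncovered. By Claim~\ref{cl:stray},
\[
\sum_{j,p}b_{j,p}\le2s'\le 2^LP\cdot C\tau/2 .
\]
An edge $e$ can be uncovered only if $(j,e)$ is inactive. So by \eqref{eq:active},
$\sum_{j,p}u_{j,p}\le2^LP\cdot\delta M/4$. Hence some $(j,p)$ satisfies
\[
\frac{b_{j,p}}{C\tau}+\frac{u_{j,p}}{\delta M}\le\frac34 .
\]
For this pair, fewer than $C\tau$ bundles leave fewer than $\delta M$ edges uncovered. So
$(\Gamma,\tau)$ is not a No instance.

We have shown that it is NP-hard to distinguish $s$-term DNFs from functions at distance more
than $2^{-\kappa C}$ from every DNF with at most $Cs/8$ terms. Given
$\eps\le\eps_0:=2^{-16\kappa}$, take $C:=\lfloor\log(1/\eps)/\kappa\rfloor$. Then
$2^{-\kappa C}\ge\eps$, and $C/8\ge c\log(1/\eps)\ge1$ for $c:=1/(16\kappa)$. This proves
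Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:learn}]
Take an instance of Theorem~\ref{thm:main} with distance $2\eps$. Run the learner for its
allotted time, using the decision tree to answer queries and label examples. Reject unless it
returns a DNF with at most $\frac c2s\log(1/\eps)\le cs\log(1/(2\eps))$ terms. In the Yes case,
with probability at least $2/3$ it returns such a DNF with error at most $\eps$. In the No case
every such DNF has error more than $2\eps$. Sampling and repetition distinguish the two cases.
Thus $\mathrm{NP}\subseteq\mathrm{BPP}$, which implies $\mathrm{NP}=\mathrm{RP}$ by the
self-reducibility of SAT.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:embed}}\label{sec:embed}

Let $k:=3B\ell$ and $m:=96k$, and let $G$ be the graph of Fact~\ref{fact:path}. For a set of
centres in $\F^m$, write $D(\sigma)$ for the Hamming distance from $\sigma$ to the nearest
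centre.

\begin{claim}\label{cl:sphere}
In time $2^{O(m)}$ one can find centres for which $\Sigma:=\{\sigma:D(\sigma)=m/4\}$ has
density at least $1/4$ in $\F^m$.
\end{claim}

\begin{proof}
Let $S=\binom m{m/4}$. For $1\le i\le m/4$ we have $\binom m{i-1}\le\frac13\binom mi$. So at
most $S/2$ points are at distance less than $m/4$ from a given $\sigma$. Make each point a
centre independently with probability $1/S$. With probability at least $1/2$, no centre is at
distance less than $m/4$ from $\sigma$. Independently, with probability at least $1-1/e$, some
centre is at distance exactly $m/4$. So the expected density of $\Sigma$ exceeds $1/4$. The
method of conditional expectations finds suitable centres in time $2^{O(m)}$.
\end{proof}

For each $\sigma\in\Sigma$ fix a nearest centre, and let $Z(\sigma)$ be the set of $m/4$
coordinates on which it differs from $\sigma$. Then
\begin{equation}\label{eq:inward}
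D(\sigma+1_Y)=m/4-|Y|\qquad\text{for every }Y\subseteq Z(\sigma).
\end{equation}
The chosen centre gives the upper bound, and the triangle inequality gives the lower bound.

\paragraph{The space and the set $X$.}
Let $n:=2m+2|E(G)|$. We write a point of $\F^n$ as $x=(o,t,a)$, where $o,t\in\F^m$ and $a$ has
two coordinates $a_{e,0},a_{e,1}$ for each edge $e$ of $G$. We call $t=t(x)$ the
\emph{terminal part} of $x$. The \emph{syndrome} $\partial x\in\F^m$ is the linear function of
$x$ given by
\[
(\partial x)_v:=o_v+t_v+\sum_{e\ni v}(a_{e,0}+a_{e,1}).
\]
Define
\[
X:=\{x:\ D(\partial x)=m/4\ \text{ and }\ D(t(x))\ge m/4-4\}.
\]
A point $h$ is a \emph{hub} if $\partial h\in\Sigma$, $t(h)\in\Sigma$, and
$|Z(\partial h)\cap Z(t(h))|\ge m/32$.

\begin{claim}\label{cl:hubs}
There are at least $2^n/128$ hubs.
\end{claim}

\begin{proof}
For uniform $h$, the part $o$ makes $\partial h$ and $t(h)$ independent and uniform. Both lie
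in $\Sigma$ with probability at least $1/16$. Condition on this event, and let $\theta_v$ be
the probability that $v\in Z(\sigma)$ for uniform $\sigma\in\Sigma$. Since
$\sum_v\theta_v=m/4$, the intersection has expected size $\sum_v\theta_v^2\ge m/16$. Its size
never exceeds $m/4$, so it is at least $m/32$ with probability at least $1/8$.
\end{proof}

\paragraph{The frames.}
Note that $m/32=3k$. For each pair $\sigma,t\in\Sigma$ with $|Z(\sigma)\cap Z(t)|\ge3k$, use
Fact~\ref{fact:path} to fix a path of $G$ on $k$ vertices inside $Z(\sigma)\cap Z(t)$. Cut it
into $B$ vertex-disjoint segments of $3\ell$ vertices each, one for each colour.

The list has one frame for each hub $h$ and each choice of integers
\[
\alpha_b\in\{1,\dots,\ell\},\qquad\beta_b\in\{2\ell+1,\dots,3\ell\}\qquad(b\in[B]).
\]
To define $w_{(b,u)}$, let $v_1,\dots,v_{3\ell}$ be the segment of colour $b$ in the path fixed
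for $(\partial h,t(h))$. The support of $w_{(b,u)}$ consists of the terminal coordinates of
$v_{\alpha_b}$ and $v_{\beta_b}$, and one coordinate for each edge $e$ of the subpath from
$v_{\alpha_b}$ to $v_{\beta_b}$. If $e=v_{\ell+r}v_{\ell+r+1}$ with $r\in[\ell]$, this
coordinate is $a_{e,u_r}$. For the other edges it is $a_{e,0}$.

The segments are vertex-disjoint, so different colours have disjoint supports. The whole list
can be constructed in time $2^{O(B\ell)}$. We now check the three properties.

\medskip\noindent\textbf{(i) Distinctness.}
The vector $h+h_I$ shows which segments are used, and hence which colours occur in $I$. Every
subpath contains the $\ell$ edges that encode $u$, so the vector determines the indices too.

\medskip\noindent\textbf{(ii) Subcubes.}
List the support of $w_i$ in order along its subpath, with the terminal coordinates first and
last. Each vertex of the subpath corresponds to two consecutive coordinates in this list.
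These are the only coordinates of $\supp(w_i)$ that affect its syndrome bit, and no other
syndrome bits are affected. Hence $\partial w_i=0$. On the other hand, suppose that
$\supp(w')\subseteq\supp(w_i)$ and $w'\notin\{0,w_i\}$. Then $w'$ contains exactly one of some
two consecutive coordinates. So $\partial w'$ is nonzero and is supported on the segment.

Now let $x\in Q_I$, and write $x=h+\sum_{i\in I}w_i'$ with $\supp(w'_i)\subseteq\supp(w_i)$.
Suppose that $w'_i\notin\{0,w_i\}$ for some $i$. Contributions from different segments cannot
cancel, so $\partial x=\partial h+1_Y$ for a nonempty $Y\subseteq Z(\partial h)$. Then
$x\notin X$ by \eqref{eq:inward}.

Otherwise $x=h_J$ for some $J\subseteq I$. In this case $\partial x=\partial h\in\Sigma$, and
$t(x)$ is obtained from $t(h)$ by flipping $2|J|$ coordinates of $Z(t(h))$. By
\eqref{eq:inward}, $D(t(x))=m/4-2|J|$. So $x\in X$ if and only if $|J|\le2$.

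\medskip\noindent\textbf{(iii) Spread.}
Fix $x$ and a rainbow set $I$ of size $r\le2$. We count the frames with $h_I=x$. In any such
frame, $\partial h=\partial x$. There are at most $m^{2r}$ possibilities for the end vertices
of the $r$ subpaths used by $I$. Together with $t(x)$, these vertices determine $t(h)$, and
hence the path, which depends only on $(\partial h,t(h))$. They then determine $\alpha_b$ and
$\beta_b$ for the colours in $I$, the vectors $w_i$ for $i\in I$, and finally $h$. The other
colours contribute $\ell^{2(B-r)}$ choices. By Claim~\ref{cl:hubs},
\[
\Pr[h_I=x]\le\frac{m^{2r}\,\ell^{2(B-r)}}{(2^n/128)\,\ell^{2B}}
\le128\,(m/\ell)^4\,2^{-n}=128\cdot288^4\,B^4\,2^{-n}.
\]
This proves Lemma~\ref{lem:embed} with $K=128\cdot288^4$.\qed

\subsection{Proof of Lemma~\ref{lem:bundle}}\label{sec:bundle}

We use the Lund--Yannakakis reduction from label cover to set cover~\cite{LY,Feige}, with
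constant parameters as in~\cite{Trevisan}. We split each set into many pieces and delete short
cycles, as in the probabilistic construction of hypergraphs of large girth. This ensures that
pairwise compatible elements lie in a single set.

Apply Fact~\ref{fact:lc} with $\gamma:=1/(64C^2)$, and let $(V,E)$ be the resulting instance.
Set
\[
A:=2q/\delta^2,\qquad R:=48\,q^3d^2A^2/\delta,\qquad T:=AR,\qquad\Delta:=dT .
\]
All of these are integers of size $2^{O(C)}$.

\paragraph{A gadget of constant size.}
A \emph{slot} is an element of $\{1,2\}\times[q]$. A \emph{sample} is a pair $(\omega,r)$, where
$\omega\in\zo^q$ and $r$ assigns a number in $[R]$ to each slot. Given a map $\pi:[q]\to[q]$,
we say that the sample \emph{belongs to} the following triples:
\begin{equation}\label{eq:belongs}
(1,a,r_{1,a})\ \text{ for each $a$ with }\omega_{\pi(a)}=0,\qquad
(2,b,r_{2,b})\ \text{ for each $b$ with }\omega_b=1 .
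\end{equation}
It \emph{avoids} a set $W\subseteq\{1,2\}\times[q]\times[R]$ if it belongs to no triple of $W$.

The gadget consists of $d$ lists of $T$ samples each. Two of its $dT$ entries \emph{agree} in a
slot if they assign that slot the same number. An entry is \emph{bad} if it agrees with another
entry in two different slots. It is also bad if it is one of three distinct entries whose three
pairs agree in three distinct slots, one slot for each pair.

\begin{claim}\label{cl:gadget}
There is a gadget with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item For every list, every $\pi$ and every $W$, the fraction of the list that avoids $W$ is at
least the probability that a uniform sample avoids $W$, minus $\delta$.
\item At most a $\delta$ fraction of the entries are bad.
\end{enumerate}
\end{claim}

\begin{proof}
Choose all entries independently and uniformly. There are at most $q^q2^{2qR}\le2^{3qR}$ pairs
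$(\pi,W)$. By Hoeffding's inequality, (a) fails with probability at most
\[
d\,2^{3qR}e^{-2\delta^2T}=d\,(8e^{-4})^{qR}<1/2 .
\]
Agreements in distinct slots are independent. So a given entry is bad with probability at most
\[
dT\,(2q/R)^2+(dT)^2(2q/R)^3\le12\,q^3d^2A^2/R=\delta/4 .
\]
By Markov's inequality, (b) fails with probability at most $1/4$.
\end{proof}

The gadget depends only on $C$, so it can be built into the reduction.

\paragraph{The instance.}
Partition $E$ into $d$ perfect matchings, and assign one list to each matching. Replace each
$e=uv\in E$ by $T$ parallel edges, one for each entry in the list of its matching. This gives
$M_0:=T|E|$ edges and degree $\Delta$. Distinct edges at a vertex carry distinct entries of the
gadget.

For $v\in V$, $a\in[q]$ and $i\in[R]$, we define a set $S(v,a,i)$ of new edges at $v$. Take a
new edge over $e=uv$, and use $\pi=\pi_e$ in \eqref{eq:belongs}. The edge lies in $S(u,a,i)$ if
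its sample belongs to $(1,a,i)$, and in $S(v,b,i)$ if its sample belongs to $(2,b,i)$. The
\emph{slots} of these two sets are $(1,a)$ and $(2,b)$ respectively. An edge lies in at most
one set for each slot, and two edges in the same set agree in its slot.

Delete the edges whose entries are bad, and call the resulting multigraph $\Gamma$. Every entry
is used equally often, so at most $\delta M_0$ edges are deleted. Declare two adjacent edges
compatible if they lie in a common set, and put $\tau:=R|V|$. The number $M$ of edges of
$\Gamma$ satisfies $M\le M_0\le\Delta\tau$. Each set, restricted to $\Gamma$, is a bundle. The
next claim gives a converse.

\begin{claim}\label{cl:helly}
Every bundle of $\Gamma$ with at least two edges is contained in one of the sets $S(v,a,i)$.
\end{claim}

\begin{proof}
Take two edges $e_1,e_2$ of the bundle and a set $S$ containing both. Suppose that an edge $e_3$
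of the bundle is not in $S$. There are sets $S_1\ni e_1,e_3$ and $S_2\ni e_2,e_3$, both
different from $S$. Distinct sets that share an edge have distinct slots. If $S_1=S_2$, then the
entries of $e_1$ and $e_2$ agree in two different slots. If $S_1\ne S_2$, then the three pairs
of entries agree in three distinct slots. In both cases the entry of $e_1$ is bad, which is a
contradiction.
\end{proof}

\medskip\noindent\textbf{The Yes case.}
Suppose that a labelling $a$ satisfies every edge. Take the $\tau$ sets $S(v,a_v,i)$ with
$v\in V$ and $i\in[R]$. Consider an edge over $e=uv$ with sample $(\omega,r)$, and let
$b=a_v=\pi_e(a_u)$. If $\omega_b=0$, the edge lies in $S(u,a_u,r_{1,a_u})$. Otherwise it lies in
$S(v,a_v,r_{2,a_v})$. So all edges are covered.

\medskip\noindent\textbf{The No case.}
Suppose that the value is at most $\gamma$, and let $\cF$ be a family of at most $C\tau$ triples
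$(v,a,i)$, each naming a set. Draw a uniform sample $(\omega,r)$. For left vertices $u$ and right
vertices $v$, define
\[
L_u:=\{a:(u,a,r_{1,a})\in\cF\},\qquad L_v:=\{b:(v,b,r_{2,b})\in\cF\}.
\]
An edge over $e=uv$ carrying this sample would be uncovered exactly when $\omega$ equals $1$ on
$\pi_e(L_u)$ and $0$ on $L_v$. We bound the probability of this event for a uniform $e\in E$.

The expected total size of the sets $L_v$, over all $v\in V$, is $|\cF|/R\le C|V|$. By
regularity, the expectation of $|L_u|+|L_v|$ is at most $2C$. So $|L_u|+|L_v|\le8C$ with
probability at least $3/4$.

Now fix $r$, and label each vertex $v$ by an independent uniform element of $L_v$, or
arbitrarily if $L_v$ is empty. An edge with $|L_u|+|L_v|\le8C$ and
$\pi_e(L_u)\cap L_v\ne\emptyset$ is satisfied with probability at least $1/(16C^2)$. Such edges
therefore make up at most a $16C^2\gamma=1/4$ fraction of $E$.

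It follows that, with probability at least $1/2$ over $e$ and $r$, we have both
$|L_u|+|L_v|\le8C$ and $\pi_e(L_u)\cap L_v=\emptyset$. In that case $\omega$ takes the required
values with probability at least $2^{-8C}$. So the event has probability at least
$2^{-8C-1}=4\delta$. Applying Claim~\ref{cl:gadget}(a) to each $e\in E$, we find that $\cF$
leaves at least $3\delta M_0$ edges uncovered before the deletion, and at least $2\delta M_0$
after it.

Finally, take any $C\tau$ or fewer bundles. By Claim~\ref{cl:helly}, those with at least two
edges are contained in the sets of such a family $\cF$. The others cover at most
\[
C\tau\le2CR|E|=(C\delta^2/q)\,M_0\le\delta M_0
\]
edges. So at least $\delta M_0\ge\delta M$ edges remain uncovered. This proves
Lemma~\ref{lem:bundle}.\qed

\section{A matching upper bound for proper learning}

\subsection{Proof of Theorem~\ref{thm:greedy}}

Let $k:=\lceil s\ln(8/\eps)\rceil$ and $w:=\lceil\log(8s/\eps)\rceil$. There are at most
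$(3^N+1)^k$ DNFs with at most $k$ terms. Draw $O(kN/\eps^2)$ examples. By Hoeffding's
inequality, with probability at least $2/3$ each of these DNFs has empirical error within
$\eps/8$ of its true error. Assume that this holds.

Call a term a \emph{candidate} if it has at most $w$ literals and is false on every negative
example. Start with the empty DNF. For up to $k$ steps, add a candidate that covers the largest
number of uncovered positive examples. This takes time $N^{O(\log(s/\eps))}$.

The terms of the target that have at most $w$ literals are all candidates. Their OR has true
error at most $s2^{-w}\le\eps/8$, and hence empirical error at most $\eps/4$. Let $U$ be the
fraction of the examples that are positive and still uncovered. If $U>\eps/4$, one of these at
most $s$ terms covers a further $(U-\eps/4)/s$ fraction. So at the end
\[
U\le\eps/4+(1-1/s)^k\le3\eps/8 .
\]
The hypothesis makes no mistake on the negative examples, so its true error is at most
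$\eps/2$.\qed

\section{Conclusion}

Allowing a small constant error does not make DNF minimization or proper learning of DNF easy,
even with membership queries and under the uniform distribution. At error $\eps$, an increase in
size by a factor $c\log(1/\eps)$ is NP-hard to achieve, while a factor $\ln(1/\eps)+O(1)$ is
achievable in quasi-polynomial time. By complementation, the same statements hold for CNF. Our
functions use a private block of variables for each vertex, so their truth tables are
exponentially long. Whether constant-error minimization is NP-hard when the input is a full
truth table is not settled by this argument.

\end{document}
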